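# Szemerédi's theorem with logarithmically many random differences, and along Hardy sequences of superpolynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a probability measure on $\mathbb Z/p$ counts arithmetic progressions correctly as soon as it is equidistributed against a fixed family of $p^{O(1)}$ test functions. It follows that Szemerédi's theorem in $[N]$ holds with differences from a random set of size $O(\log N)$, as conjectured by Frantzikinakis, Lesigne and Wierdl. The best previous bounds were powers of $N$. We also obtain Hardy field functions asymptotic to $t^{(\log t)^c}$ that are good for multiple recurrence and convergence of every order, answering a question of Frantzikinakis.

## 1. Introduction

Ferré Moragues and Koutsogiannis [FK] proved strong equidistribution properties of $n^{(\log n)^c}$. They also identified the obstacle to going further: van der Corput's method gives no control of multiple ergodic averages along such sparse sequences. Two known problems concern this lack of control.

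*Superpolynomial growth.* Multiple recurrence and convergence are well understood for Hardy sequences of polynomial growth [FW, Fr10, BMR]. For faster growth there are exponential sum estimates [BP], single ergodic theorems [FK], and joint ergodicity on nilsystems [Fr21]. Frantzikinakis [Fr16] asked for one Hardy field function of superpolynomial growth that is good for multiple recurrence and convergence along arithmetic progressions.

*Random differences.* Frantzikinakis, Lesigne and Wierdl [FLW] conjectured that a random set of $\omega(\log N)$ differences suffices for Szemerédi's theorem in $[N]$; see [Da] for this formulation. For $k$-term progressions the best bounds were $N^{1-2/k+o(1)}$, due to Briët, Dvir, Gopi and Castro-Silva [BDG, BGo, BC], and $O(N^{1-c/\log\log k})$, due to Dahia [Da]. Altman [Al] derived the case $k=3$ from a conjecture on approximation by nilsequences, which Briët and Green [BGr] disproved.

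We solve both problems. Call a sequence $(a_n)$ *good* if, for every $\ell$, every invertible probability preserving system and all bounded $f_1,\dots,f_\ell$, the averages
$$\mathbb E_{n\le N}\,T^{a_n}f_1\cdot T^{2a_n}f_2\cdots T^{\ell a_n}f_\ell$$
converge in $L^2$ to the same limit as for $a_n=n$. By Furstenberg's theorem [Fu], every set of positive upper density then contains arbitrarily long progressions with difference in $\{a_n\}$.

**Theorem A.**

1. For all $k$ and $\alpha>0$ there is $C$ with the following property. Choose each element of $[N]$ independently with probability $\sigma\ge C\log N/N$. With probability $1-o(1)$, every $A\subset[N]$ with $|A|\ge\alpha N$ contains a $k$-term progression whose difference was chosen.
2. Choose each $n\in\mathbb N$ independently with probability $\sigma_n$, where $\sigma_n$ is nonincreasing and $n\sigma_n/\log n\to\infty$. Almost surely the resulting sequence is good.

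The order $\log N$ is optimal already for $k=2$; see [Al].

**Theorem B.** Let $0<c<1$ and let $\omega_1,\omega_2,\dots$ be independent standard Gaussians. Almost surely
$$a(t)=t^{(\log t)^c}\Big(1+\sum_{j\ge1}\omega_j(\log t)^{-j}\Big)$$
belongs to a Hardy field, and $(\lfloor a(n)\rfloor)$ is good.

Both follow from a deterministic theorem. For a finite $J\subset\mathbb Z$ and a probability measure $\mu$ on $\mathbb Z/p$, put
$$\Lambda_\mu\big((f_j)_{j\in J}\big)=\mathbb E_{d\sim\mu}\mathbb E_x\prod_{j\in J}f_j(x+jd).$$
Write $\Lambda$ when $\mu$ is uniform.

**Theorem C.** For all $J$ and $\varepsilon>0$ there are $C,\delta>0$, and for each prime $p$ a family $\mathcal T$ of at most $p^C$ functions on $\mathbb Z/p$ bounded by $1$, with the following property. If $|\mathbb E_\mu\phi-\mathbb E\phi|\le\delta$ for all $\phi\in\mathcal T$, then $|\Lambda_\mu-\Lambda|\le\varepsilon$ on all $1$-bounded functions.

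The proof gives no explicit constants. It does not cover the unperturbed function $t^{(\log t)^c}$ or the two conjectures stated in [FK]. The infinite version of the conjecture in [FLW], which assumes only $n\sigma_n\to\infty$, also remains open.

**Method.** Suppose a Gowers uniform function contributes to $\Lambda_\mu$. After conditioning on a suitable $\sigma$-algebra, this correlation becomes an exact multiplicative identity on a countable cover (§§3–5). A Vandermonde determinant then produces a solution of the identity with several translation symmetries. A rigidity argument extends these symmetries to a whole Bohr set, which is impossible (§6).

Section 4 is a measurable form of the Toyoda–Bruck and Aczél–Belousov–Hosszú theorems on medial quasigroups. The exact identities are modelled on Ledrappier's example. Joinings whose proper marginals are independent are also central to Rokhlin's multiple mixing problem, recently solved in [OA]; we do not use that result.

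## 2. The limit setting

Write $T^hf(x)=f(x+h)$ and $\Delta_hf=T^hf\cdot\bar f$. For $\mathbf a\in(\mathbb Z/p)^r$, let $L=\mathbb Z^r+\mathbb Z\mathbf a/p$. Let $\iota(h)\in L\cap[-\frac12,\frac12)^r$ be the representative of $h\mathbf a/p$.

The $1$-bounded nilsequences on $[p]$ of degree and complexity at most $n$ have a uniform $1/n$-net of size $p^{O_n(1)}$ [Al, Proposition 2.2]. Let $\mathcal S_{p,n}$ consist of the members of this net multiplied by indicators of intervals. Let $\mathcal T_{p,n}$ consist of the following $p^{O_n(1)}$ functions of $d$:

- all characters;
- the functions $\mathbb E_x\prod_{j\in J}\phi_j(x+jd)$, for $J\subset[-n,n]$ and $\phi_j\in\mathcal S_{p,n}$;
- the indicator that $\iota(d-g_0),\iota(g_1),\dots,\iota(g_{3r-1})$ generate a subgroup of index at most $I$ in $L$, for $r,I\le n$ and all $\mathbf a$ and $g_i$.

If Theorem C fails, there are counterexamples $(p_n,\mu_n)$ that pass the tests $\mathcal T_{p_n,n}$ with error $1/n$. The character tests force $p_n\to\infty$. Take an ultraproduct. We obtain a hyperfinite group $G=\mathbb Z/p$ and an internal measure $\mu$.

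We give $G$ its uniform Loeb measure and write $D$ for the Loeb space of $\mu$. Products carry the Loeb measure of the internal product. We use Keisler's Fubini theorem, internal liftings of measurable functions, and countable saturation. Integers are standard unless stated otherwise, and *limited* means bounded by a standard number.

Let $\mathcal N$ be the translation invariant $\sigma$-algebra on $G$ generated by nilsequences of standard degree and complexity, cut off to intervals. The inverse theorem for the Gowers norms and its converse [GTZ] say that, for bounded $f$,
$$\mathbb E(f|\mathcal N)=0\iff\|f\|_{U^k}=0\text{ for all }k.$$

**Lemma 2.1.** The measure $\mu$ has the following properties.

- **(H1)** Every nontrivial internal character has mean zero on $D$.
- **(H2)** For every $J$, we have $\Lambda_\mu=\Lambda$ on $L^\infty(\mathcal N)$.
- **(H3)** Suppose $a_1,\dots,a_r$ satisfy no nontrivial integer relation, and let $g_1,\dots,g_{3r}\in G$. For almost every $(d_i)\in D^{3r}$, the points $\iota(d_i-g_i)$ internally generate a subgroup of limited index in $L$.

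*Proof.* The first two kinds of tests give (H1) and (H2). By the third kind, replacing one variable at a time, it suffices to prove (H3) for independent uniform points.

Take a reduced basis $e_1,\dots,e_r$ of $L$ with $N_j=1/|e_j|$ nondecreasing. The dual lattice has no nonzero limited vector, so every $N_j$ is unlimited. The $j$th coordinate of any $\iota(g)$ is $O(N_j)$. If $e_j$ has order at least $u$ modulo an internal subgroup $L'$, then counting disjoint translates by multiples of $e_j$ gives
$$\mathbb P(\iota(g)\in L')\ll 1/u+1/N_j.$$

Suppose that the first $3(j-1)$ points and $e_j,\dots,e_r$ generate a subgroup of limited index $I$. Let $Q$ be the quotient of $L$ by these points, the next point, and $e_{j+1},\dots,e_r$. By the estimate above, $Q$ is almost surely internally finite. A determinant bound then gives $|Q|\ll N_j^j$.

Add two more points. If a prime power $u$ still divides the order of $e_j$, then $I$ times each new point lies in $\langle ue_j\rangle\subset Q$. This has probability $O((I/u+1/N_j)^2)$. The sum over prime powers $u>U$ dividing $|Q|$ is $O(I^2/U+N_j^{-2}\log N_j)$. So the new quotient almost surely has limited order. Induct on $j$. ∎

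By (H1) and Parseval, for every integer $c\neq0$,
$$\mathbb E_{d\in D}\int f\,T^{cd}g=\int f\int g. \tag{2.1}$$
Applying this to $\Delta_hf,\Delta_hg$ and averaging over $h\in G$ gives
$$\|f\|_{U^2}=0\ \Longrightarrow\ \int f\,T^{cd}g=0\quad\text{for a.e. }d. \tag{2.2}$$

By (H2), the next theorem implies Theorem C.

**Theorem 2.2.** Assume (H1)–(H3). If $f_j$ $(j\in J)$ are $1$-bounded and $\mathbb E(f_j|\mathcal N)=0$ for some $j$, then $\int\prod_jT^{jd}f_j=0$ for almost every $d\in D$.

Applied to the iterated derivatives $\Delta_{h_1}\cdots\Delta_{h_k}f_j$, the theorem shows that this product has vanishing Gowers norms. So for any bounded $f_j$ it implies
$$\mathbb E\Big(\prod_jT^{jd}f_j\,\Big|\,\mathcal N\Big)=\prod_jT^{jd}\,\mathbb E(f_j|\mathcal N)\quad\text{for a.e. }d. \tag{2.3}$$

We prove Theorem 2.2 by induction on $|J|$. The case $|J|\le2$ follows from (2.2). Throughout §§3–6, fix a counterexample with $|J|=q+1\ge3$ minimal. The hypotheses are preserved by dilating $\mu$, so we may assume $\min J=0$ and $\gcd J=1$. Put $\ell=\max J$.

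## 3. An auxiliary σ-algebra

List the sets $(J\setminus\{i,i'\})-i$, for distinct $i,i'\in J$, as $O_1,O_2,\dots$, each occurring infinitely often. Each consists of $q-1$ nonzero integers.

Let $X$ be the space of points $\mathbf x=(x,s_1,s_2,\dots)$, with $x\in G$ and $s_n\in D$. Formally, take a hyperfinite product and keep the $\sigma$-algebra $\mathcal X$ generated by Loeb sets depending on finitely many standard coordinates. The map $T^h$ translates $x$. Let $\Sigma$ be the group of finitary permutations of the $s_n$ that preserve the types $O_n$.

Let $\mathcal B$ be generated by all bounded measurable functions of the form
$$b\big(x+cs_n,\ (s_i)_{i\le m,\ i\ne n}\big),\qquad c\in O_n.$$
It is invariant under $\Sigma$ and all $T^h$. On $X\times D^l$ we define $\mathcal B$ in the same way, allowing $b$ to depend on the $l$ parameters.

**Renaming.** Suppose $R$ is integrated against a product of bounded functions involving a further parameter $e\in D$, on which $R$ does not depend. Approximate $R$ and each factor by functions of the same form that involve only $s_1,\dots,s_m$. For $n>m$ we can then substitute $s_n$ for $e$ without changing the integral. A $\mathcal B$-measurable factor stays $\mathcal B$-measurable. A factor $T^{ce}u$, where $c\in O_n$ and $u$ does not depend on $e$, *becomes* $\mathcal B$-measurable.

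**Lemma 3.1.**

(a) Conditional expectation on $\mathcal B$ commutes with fixing the parameters, for almost every value of them.

(b) A $\Sigma$-invariant function on $X$ is a function of $x$.

(c) Let $J'\subsetneq J$ and $u_j\in L^\infty(X)$. For almost every $d$, the functions $T^{jd}u_j$ $(j\in J')$ are independent given $\mathcal B$.

(d) For $f\in L^\infty(G)$, we have $\mathbb E(f|\mathcal B)=\mathbb E(f|\mathcal N)$.

*Proof.* (a) Suppose $F\perp\mathcal B$ on $X\times D^l$. Fix a finite list of generator types. For each parameter value, choose internally a product of $1$-bounded generators of these types that maximizes the real correlation with a lifting of $F$. The result is $\mathcal B$-measurable on $X\times D^l$. Hence the maximum vanishes almost everywhere.

(b) The function is approximated both by a function of $(x,s_1,\dots,s_m)$ and by a permuted copy using disjoint coordinates. These two are independent given $x$.

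(c) Suppose $\mathbb E(u_i|\mathcal B)=0$. Translate by $-id$, and rename $d$ as $s_n$ with $O_n\supset(J'\setminus\{i\})-i$. This shows that $\prod_jT^{jd}u_j\perp\mathcal B$. Now use (a).

(d) First let $f\in L^\infty(\mathcal N)$ and $f'=f-\mathbb E(f|\mathcal B)$. By (b), $f'$ is a function of $x$. By (c), $\int\Delta_{\ell d_1}\cdots\Delta_{\ell d_k}f'=0$ for almost all $d_1,\dots,d_k$. Using (2.1) in each variable, we get $\|f'\|_{U^k}=0$ for all $k$. Hence $\|f'\|_2^2=\langle f',f\rangle=0$.

Now let $|f|\le1$ and $\mathbb E(f|\mathcal N)=0$. We must show that
$$\delta=\mathbb E\, f(x)\prod_{n\le m}\prod_{c\in O_n}b_{n,c}\big(x+cs_n,(s_i)_{i\le m,\,i\ne n}\big)$$
vanishes for all $\{0,1\}$-valued $b_{n,c}$.

Take independent $s_{n,i}\in D$ for $n\le m$ and $i\le M$. For an integer matrix $\omega$, put $x_\omega=x+\sum\omega_{n,i}s_{n,i}$. Let $\Omega$ consist of the matrices whose $n$th row, for each $n$, has exactly one zero, in position $i_n$, and has its other entries in $O_n$. For each $\omega\in\Omega$, the integrand evaluated at $(x_\omega,s_{1,i_1},\dots,s_{m,i_m})$ has mean $\delta$.

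The value of $b_{n,c}$ there depends on $\omega$ only through the matrix obtained by changing the zero in row $n$ to $c$. For each $n$ there are at most $(q-1)|\Omega|/M$ such matrices. So the average of the integrands is $|\Omega|^{-1}\sum_\omega\beta_\omega f(x_\omega)$, where $\beta\in\{0,1\}^\Omega$ belongs to a fixed list of at most $2^{mq^2|\Omega|/M}$ vectors.

Apply (2.3) to the smaller patterns $O_n\cup\{0\}$, one direction at a time. For almost all $(s_{n,i})$, the variables $f(x_\omega)$ are independent given $\mathcal N$, with conditional mean zero. Hoeffding's inequality and a union bound give $|\delta|\ll\sqrt{mq^2/M}$. Let $M\to\infty$. ∎

Choose a countably generated $\Sigma$-invariant $\sigma$-algebra $\mathcal Y\subset\mathcal X$, making all $f_j$ measurable, with the following closure property. For $u\in L^\infty(\mathcal Y)$ and $j\in J$, on $X\times D$,
$$\mathbb E\Big(T^{jd}u\,\Big|\,\mathcal B\vee\bigvee_{j'\ne j}T^{j'd}\mathcal X\Big)\quad\text{is measurable for}\quad\mathcal B\vee\bigvee_{j'\neq j}T^{j'd}\mathcal Y. \tag{3.1}$$
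Here $T^{j'd}\mathcal X$ is generated by the functions $(\mathbf x,d)\mapsto u(T^{j'd}\mathbf x)$. Each conditional expectation involves only countably many functions on $X$, so countably many enlargements produce such a $\mathcal Y$.

Let $y$ generate $\mathcal Y$ and take values in a countable product of discs, on which $\Sigma$ acts by permuting coordinates. Consider the array
$$y_{ij}=y(T^{id'+jd}\mathbf x),\qquad i,j\in J.$$

**Lemma 3.2.** For almost every $(\mathbf x,d,d')$, the conditional law of this array given $\mathcal B$ has the following properties and their transposes.

- **(A1)** Any $q$ rows are independent.
- **(A2)** Let $a,b$ be distinct cells of one column. The law of $y_a$ given all entries except $y_a,y_b$ depends only on the other entries of the row of $a$.

*Proof.* For (A1), fix $d$ and apply Lemma 3.1(c) in $d'$.

For (A2), let $a=(i,j)$ and $b=(i',j)$, and translate by $-id'$. Let $R$ be $T^{jd}u$ minus the conditional expectation in (3.1). Integrate $R$ against a $\mathcal B$-measurable function times a product of functions of the entries other than $y_a,y_b$.

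Rename $d'$ as $s_n$, with $O_n=(J\setminus\{i,i'\})-i$. The factors in column $j$ become $\mathcal B$-measurable. The factors in a column $j'\neq j$ become $T^{j'd}\mathcal X$-measurable. So the integral vanishes. ∎

## 4. Arrays are abelian

A *phase* is a unimodular function of one random variable, taken modulo constants. A tuple of phases along a row or column is *exact* if its product is constant.

**Lemma 4.1.** Let $q+1\ge3$ unimodular random variables have constant product, and let any $q$ of them be independent. Then all are constant or all have mean zero. Consequently, two exact tuples on one line are equal in every entry or orthogonal in every entry.

*Proof.* The absolute values $m_j$ of the means satisfy $m_j=\prod_{i\ne j}m_i$. So they have a common value $m$, and $m=m^q$. Apply this to the ratio of two tuples for the last claim. ∎

An array is *Latin* if each entry is a function of the rest of its row, and also a function of the rest of its column.

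**Lemma 4.2.** Let $(w_{ij})$ be a $3\times3$ Latin array with values in standard probability spaces $Y_{ij}$, and suppose each $2\times2$ subarray has independent entries. Fix a cell $a$, and let $b,c$ be the other cells of a line through $a$. Fixing $w_c=t$ gives an isomorphism $\rho_t:Y_a\to Y_b$.

For independent $t,t'$, the law of $\rho_{t'}^{-1}\rho_t$ is the same for all four choices of $(b,c)$. It is Haar measure on a compact abelian group $\Gamma\subset\operatorname{Aut}(Y_a)$ acting ergodically. Each $\Gamma$-eigenfunction of $w_a$ is a product of a function of $w_b$ and a function of $w_c$.

*Proof.* Use indices $0,1,2$ and take $a=(1,1)$. Write $t=w_{12}$, $u=w_{21}$ and $e=w_{22}$. We have isomorphisms $\rho_t:Y_{11}\to Y_{10}$ and $\gamma_u:Y_{11}\to Y_{01}$. The map $\rho_t\gamma_u^{-1}$ can also be computed through $Y_{00}$, so it depends only on $(w_{02},w_{20})$.

The variables $w_{02},w_{20},e$ are independent, and $t=t(w_{02},e)$, $u=u(w_{20},e)$. Replace $e$ by an independent copy $e'$, obtaining $t',u'$. Then $t,t'$ are independent, as are $u,u'$, and
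$$\tau:=\rho_{t'}^{-1}\rho_t=\gamma_{u'}^{-1}\gamma_u .$$
By symmetry, all four laws equal one measure $m$.

The first expression for $\tau$ does not involve $w_{20}$, and the second does not involve $w_{02}$. So $\tau$ is a function of $(e,e')$. It is therefore independent of $t$, and also independent of $t'$. Conditioning on $t'$ in
$$\rho_{t''}^{-1}\rho_t=(\rho_{t''}^{-1}\rho_{t'})(\rho_{t'}^{-1}\rho_t)$$
gives $m*m=m$. An idempotent probability measure on a Polish group is Haar measure on a compact subgroup [Pa, Theorem III.3.1]. Call this subgroup $\Gamma$.

For a typical $t_0$, the element $k(t)=\rho_{t_0}^{-1}\rho_t$ is Haar distributed, and
$$\rho_{t_0}^{-1}w_{10}=k(t)\,w_{11}.$$
This gives the claim about eigenfunctions. Since $w_{10}$ and $w_{11}$ are independent, $\Gamma$ acts ergodically, so $Y_{11}$ is a homogeneous space of $\Gamma$.

Finally, exchange the roles of $w_{10}$ and $w_{12}$. The resulting automorphisms have the form $k^{-1}z\mapsto k^{-1}z'$ for fixed $z,z'$, so they commute with $\Gamma$. They also have law $m$. Hence $\Gamma$ is abelian. ∎

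Now consider an array satisfying (A1), (A2) and their transposes. For a cell $a$, the *row operation* at $a$ sends functions $g_b$ at the other cells of its row to $\mathbb E(\prod_bg_b(y_b)\mid y_a)$. By (A1) it is bounded on $L^2$ in all its arguments.

Let $\mathcal R_a$ be the closed span of its outputs. Let $\mathcal R_a^*\subset\mathcal R_a$ consist of the $L^2$ functions of $y_a$ that are also functions of the rest of the row. Define the column operation, $\mathcal C_a$ and $\mathcal C_a^*$ in the same way. A phase at $a$ is *doubly exact* if it belongs to exact tuples in both its row and its column.

**Proposition 4.3.**

(i) Every doubly exact phase extends to an array of phases with all rows and columns exact.

(ii) A function in $\mathcal R_a$ that is orthogonal to all doubly exact phases is orthogonal to $\mathcal C_a$.

*Proof.* **Step 1: determinism.** Let $R_{i'}$ be functions of the rows $i'\ne i$. By (A1) and the transpose of (A2), $\mathbb E(\prod R_{i'}\mid y_{ij})$ is the column operation applied to the functions $\mathbb E(R_{i'}|y_{i'j})$.

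In particular, take functions at the $q^2$ cells outside the row and column of $a$. Applying row operations and then the column operation gives the same result as applying column operations and then the row operation. We call this the *interchange law*.

We claim that a column operation with one input in $\mathcal R$ has output in $\mathcal R^*$. Let $a=(i,j)$, and let that input be at $(i',j)$. It suffices to consider the output $F=\mathbb E(U|y_a)$, where
$$U=\prod_{i''\ne i,i'}g_{i''}(y_{i''j})\prod_{j'\ne j}h_{j'}(y_{i'j'}).$$
Let $R$ be a function of row $i$. The first paragraph, used at a cell $(i'',j)$, shows that $\mathbb E(RU)$ depends only on $\mathbb E(R|y_a)$. So $F=\mathbb E(U|\text{row }i)$.

Put $F'=F-\mathbb E(F|\text{rest of row }i)$. By (A2), $F'\perp U$. Hence $F'\perp F$, and so $F'=0$. This proves the claim, and its transpose follows in the same way.

**Step 2: a Latin array.** The space $\mathcal W_a=\mathcal R_a^*\cap\mathcal C_a^*$ consists of the $L^2$ functions of some random variable $w_a$. Let $\Pi$ be the projection onto it. We claim that along a row
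$$\mathbb E\prod_b g_b=\mathbb E\prod_b\Pi g_b\qquad\text{whenever some }g_b\in\mathcal C_b. \tag{4.1}$$
By Step 1, a row operation with one input in $\mathcal C$ has output in $\mathcal C^*\subset\mathcal C$. So we may project all the other $g_b$ onto $\mathcal C_b$. When all inputs lie in $\mathcal C$, the interchange law and Step 1 put the output in $\mathcal R^*$ as well. So we may then apply $\Pi$ to each $g_b$ in turn. This proves (4.1).

By (4.1) and its transpose, $(w_a)$ is Latin. Also, a function in $\mathcal R_a$ that is orthogonal to $\mathcal W_a$ is orthogonal to $\mathcal C_a$.

**Step 3: a basis of phases.** Choose a $3\times3$ subarray of $w$ through $a$, and condition on all entries outside it. The whole array is parametrized by any $q\times q$ subarray, whose entries are independent. So Lemma 4.2 applies to the conditional law.

The resulting group $\Gamma$ is a function of the conditioned entries in the row of $a$. It is also a function of those in its column. These are independent, so $\Gamma$ is constant. Changing the chosen rows and columns separately shows that $\Gamma$ does not depend on the subarray.

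The eigenfunctions of $\Gamma$ form a basis of phases for $\mathcal W_a$. Write one of them as a function of the other $q$ entries of the row. It splits as a product in each pair of variables when the rest are fixed, so it is a product of $q$ phases. The same holds for the column. Thus $\mathcal W_a$ has a basis of doubly exact phases, which proves (ii).

For (i), a doubly exact phase lies in $\mathcal W_a$. By (4.1), its row partners also lie in $\mathcal W$. By Lemma 4.1 they are basis elements, so each extends to an exact column. The product of the other $q$ rows is now constant. These rows are independent, so each is exact. ∎

## 5. An exact identity on a cover

A *cover* is a $\mathcal B$-measurable subset of $X\times\mathbb N$, with counting measure on the fibres. We write $|\cdot|$ for its measure. Measurability and $\mathbb E(\cdot|\mathcal B)$ are understood separately for each second coordinate. For unimodular functions, $v\sim v'$ means that $v/v'$ is $\mathcal B$-measurable.

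A *lift* of $T^h$, or of $\sigma\in\Sigma$, is a bijection over that map whose action on the fibres is $\mathcal B$-measurable. Lifts preserve measure and commute with $\mathbb E(\cdot|\mathcal B)$.

Our covers carry a lifted action of $\Sigma$. A set or function is *admissible* if it is $\mathcal B$-measurable and $\Sigma$-invariant. A set is *tame* if it is admissible and has fibres of bounded size. Let $\mathcal M$ be the space of admissible $L^2$ functions.

**Lemma 5.1.** Let $\alpha_d$ be a measurable family of partially defined lifts of $T^{cd}$, with $c\neq0$, commuting with $\Sigma$. Put $Q\xi=\mathbb E_d\,\xi\circ\alpha_d$, where undefined terms are zero. For tame $K$, the operator $1_KQ$ is compact on $\mathcal M$.

*Proof.* Let $(\xi_i)$ be orthonormal in $\mathcal M$. By Lemma 3.1(b), the fibre sums of $\xi_i\bar\xi_{i'}$ are functions of $x$. By (2.1), the functions $\bar\xi_i(u)\xi_{i'}(u')$ are therefore orthonormal on the space of triples $(u,d,u')$ with $u$ over $\mathbf x$ and $u'$ over $T^{cd}\mathbf x$.

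The matrix entries of $1_KQ$ are their integrals over $\{u\in K,\ u'=\alpha_du\}$, a set of finite measure. By Bessel's inequality, $1_KQ$ is Hilbert–Schmidt. ∎

**Proposition 5.2.** There are a cover $\mathcal O$ that is a countable union of tame sets, a set $E\subset D$ of positive measure, and measurable families of lifts $\alpha_{j,d}$ of $T^{jd}$ $(j\in J,\ d\in E)$, with $\alpha_{0,d}=\mathrm{id}$, such that the following hold.

(i) The lifts commute with $\Sigma$, and $\alpha_{j,d}$ commutes with $\alpha_{i,d'}$ for almost every $(d,d')$. The family is *ergodic*: an admissible set invariant under almost all $\alpha_{j,d}$ is null or conull.

(ii) There is a unimodular $v$ on $\mathcal O$ with $\mathbb E(v|\mathcal B)=0$, with $v\circ\sigma\sim v$ for $\sigma\in\Sigma$, and with
$$\prod_{j\in J}v\circ\alpha_{j,d}\sim1\quad\text{for a.e. }d\in E. \tag{5.1}$$

(iii) There are $1$-bounded $\Sigma$-invariant functions $F_j$ with tame supports, each a $\mathcal B$-measurable multiple of $v$, such that the admissible functions
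$$\psi_d=\prod_jF_j\circ\alpha_{j,d}$$
do not vanish almost everywhere on $\mathcal O\times E$.

*Proof.* **The phases.** Let $\nu_{\mathbf x}$ and $\lambda_{\mathbf x,d}$ be the conditional laws, given $\mathcal B$, of $y$ and of $(T^{jd}y)_{j\in J}$. A *$d$-tuple* is an exact tuple for some $\lambda_{\mathbf x,d}$; its $j$th entry lies over $T^{jd}\mathbf x$. Let $\mathcal P_{\mathbf x}$ be the set of phases in $L^2(\nu_{\mathbf x})$ that occur over $\mathbf x$ in a $d$-tuple for a positive measure set of $d$.

By Proposition 4.3(ii) and Lemma 4.1, a row-exact phase and a column-exact phase at the same cell are equal or orthogonal. Hence $\mathcal P_{\mathbf x}$ is orthonormal, and in particular countable, for almost every $\mathbf x$.

Exactness is a Borel condition on the law and the phases. By Lemma 3.1(a), the distribution over $d$ of $\lambda_{T^{-jd}\mathbf x,d}$ is $\mathcal B$-measurable in $\mathbf x$. The Lusin–Novikov theorem therefore enumerates the sets $\mathcal P_{\mathbf x}$ as a cover $\mathcal P$, with measurable representatives $\theta_{\mathbf x,k}$. The definition is symmetric under $\Sigma$, so $\Sigma$ lifts to $\mathcal P$. Put
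$$v(\mathbf x,k)=\theta_{\mathbf x,k}(y(\mathbf x)),\qquad F_j=\mathbb E(f_j\bar v|\mathcal B)\,v .$$
Then $v\circ\sigma\sim v$, and $F_j$ is $\Sigma$-invariant. By Bessel's inequality, each set $\{|F_j|>\eta\}$ with $\eta>0$ is tame.

Proposition 4.3(i) gives, for almost every $(\mathbf x,d,d')$:

$(*)$ If one entry of a $d$-tuple is the $i$th entry of a $d'$-tuple, then so is every entry.

Thus a $d$-tuple with one entry in $\mathcal P$ almost surely has all its entries in $\mathcal P$. By Lemma 4.1, any entry determines the tuple. So passing from the $i$th entry to the $j$th defines a partial lift $\alpha_d^{ij}$ of $T^{(j-i)d}$, commuting with $\Sigma$.

**They carry the correlation.** Fix $\mathbf x$. Let $S_d\in L^2(\nu_{\mathbf x})$ be the conditional expectation, under $\lambda_{\mathbf x,d}$, of $\prod_{j\neq0}T^{jd}f_j$ given the $0$th coordinate. Let $S_d^\circ$ be $S_d$ minus its projection onto those $0$th entries of $d$-tuples that lie in $\mathcal P_{\mathbf x}$.

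Each of the countably many remaining $0$th entries occurs for only a null set of $d'$. So Proposition 4.3(ii) gives $S_d^\circ\perp S_{d'}^\circ$ for almost every $(d,d')$. Since $L^2(\nu_{\mathbf x})$ is separable, $S_d^\circ=0$ almost everywhere. Expanding $S_d$ gives
$$\mathbb E\Big(\prod_jT^{jd}f_j\,\Big|\,\mathcal B\Big)=\sum_{(\theta_j)}\prod_j\langle f_j,\theta_j\rangle ,$$
where the sum is over $d$-tuples in $\mathcal P$, normalized to have product $1$. Because $(f_j)$ is a counterexample, $\prod_jF_j\circ\alpha_d^{0j}$ is not almost everywhere zero.

**An ergodic component.** Let $\mathcal P'$ be the essential union of the tame sets. Partial lifts commuting with $\Sigma$ preserve tameness, so $\mathcal P'$ is invariant.

Consider the $\sigma$-algebra of admissible subsets of $\mathcal P'$ that are invariant under almost all $\alpha_d^{ij}$. Their indicators commute with the compact operators of Lemma 5.1. These operators therefore vanish on its nonatomic part. But every point of $\mathcal P'$ lies in the domain of some $\alpha_d^{ij}$, $i\neq j$, for a positive measure set of $d$. So the nonatomic part is null. Choose an atom $\mathcal O$ on which $\prod_jF_j\circ\alpha_d^{0j}$ is not almost everywhere zero.

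By $(*)$, for almost every $d'$, the set of points of $\mathcal O$ that are $i$th entries of $d'$-tuples is invariant. It is therefore null or conull. If it is conull for one $i$, it is conull for all $i$. Let $E$ be the set of such $d'$, and put $\alpha_{j,d}=\alpha_d^{0j}$. These maps are bijections, and the arrays of Proposition 4.3(i) show that they commute.

Exactness is (5.1). One $f_j$ is orthogonal to $\mathcal B$ by Lemma 3.1(d), so some phases in $\mathcal O$ are nonconstant. Lemma 4.1 and ergodicity give $\mathbb E(v|\mathcal B)=0$. Finally, restrict each $F_j$ to $\{|F_j|>\eta\}$ for a small $\eta$. ∎

## 6. The exact identity is impossible

In this section $d,e,e'$ range over $E$, with normalized measure, unless stated otherwise.

### 6.1. Lifting small translations

Let $\mathcal M_0$ consist of those $\xi\in\mathcal M$ for which the functions $\xi\circ\alpha_{j,d}$ lie in a single separable subspace, for all $j$ and almost all $d$. This space is closed and is invariant under almost all $\alpha_{j,d}^{\pm1}$. It is closed under lattice operations, and contains the indicators of the sets $\{|\xi|>t\}$, $t>0$.

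It is also nonzero. Indeed, $Q\xi=\mathbb E_d\,\xi\circ\alpha_{\ell,d}$ commutes with almost all the lifts, and has separable range by Lemma 5.1. So its range lies in $\mathcal M_0$.

Let $\mathcal Z\subset\mathcal N$ be generated by the characters of $G$. If $1_A\in\mathcal M_0$, the fibre size of $A$ is $\mathcal Z$-measurable. To see this, let $g$ be a bounded truncation of the fibre size, and put $g'=g-\mathbb E(g|\mathcal Z)$. The translates $T^{\ell d}g'$ almost all lie in one separable space. By (2.2) they are almost all orthogonal to that space. So $g'=0$.

Let $n$ be the least positive fibre size that occurs, with positive probability, among such sets. A *sheet* is a set $A$ with $1_A\in\mathcal M_0$ and all fibres of size $0$ or $n$. Non-null sheets exist, since $\mathcal M_0$ is closed under multiplication by $L^\infty(\mathcal Z)$. By minimality of $n$, two sheets are equal or disjoint in almost every fibre. By ergodicity, $\mathcal O$ is a disjoint union of sheets $A_1,A_2,\dots$. Restrict $F_0$ to one sheet $A=A_i$, keeping $\psi\not\equiv0$.

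By separability, there is a countable group $\Xi\ne0$ of characters that makes the fibre sizes of all the sets $A_i\cap\alpha_{j,d}^{-1}A_{i'}$ measurable, for almost all $d$. Let $Z$ be the compact dual of $\Xi$, and let $z:G\to Z$ be the natural map.

Send a point of $A_i$ over $\mathbf x$ to $(z(x),i)$. This defines a factor map $\zeta:\mathcal O\to\tilde Z\subset Z\times\mathbb N$. Almost every $\alpha_{j,d}$ induces an automorphism of $\tilde Z$ over translation by $jz(d)$. The essential ranges of these automorphisms generate a closed subgroup $\mathcal K$ of the Polish group of automorphisms of $\tilde Z$ over translations. The group $\mathcal K$ is abelian and acts ergodically. Let $\pi:\mathcal K\to Z$ record the translation.

Choose integers $n_j$ with $\sum_jn_jj=1$. Put $\alpha_d=\prod_j\alpha_{j,d}^{n_j}$, in a fixed order. This is a lift of $T^d$, and it induces an element $\kappa_d\in\mathcal K$ with $\pi(\kappa_d)=z(d)$.

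By (H1), $\pi(\mathcal K)$ has positive Haar measure, so it is open. By the open mapping theorem, $\pi$ is an open map. Its kernel is discrete: an element of the kernel near the identity fixes a positive measure part of $\zeta(A)$, and so fixes everything by ergodicity. Thus $\pi$ has a local inverse near $0$, which is a continuous local homomorphism.

The group $\Xi$ is torsion-free. We can therefore choose $a_1,\dots,a_r$, with $r\ge1$ and no nontrivial integer relation, and $0<\rho<1/10$, such that this local homomorphism is defined on a neighbourhood of the closure of $z(B+B)$, where
$$B=\{h\in G:|\iota(h)|_\infty\le\rho\}.$$
Write $\kappa(h)$ for its value at $z(h)$.

### 6.2. Producing symmetries

For a lift $\gamma$, write $\Delta_\gamma v=(v\circ\gamma)\bar v$.

**Lemma 6.1.** We can change $v$ and $F_j$, keeping Proposition 5.2 and $\operatorname{supp}F_0\subset A$, so that the following holds. There are $g_1,\dots,g_{3r}\in G$ with $|\iota(g_i)|_\infty\le\rho/(6r)$, whose images under $\iota$ internally generate a subgroup of limited index in $L$. Each $T^{g_i}$ has a lift $\gamma_i$ that induces $\kappa(g_i)$ and satisfies $v\circ\gamma_i\sim v$.

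*Proof.* The maps $\beta_{j,d}=\alpha_{j,d}\alpha_d^{-j}$ are lifts of the identity. For almost every $d$, they commute with $\Sigma$ and with almost all $\alpha_{i,d'}$. By ergodicity, two such maps have equal or disjoint graphs. So there are only countably many of them. Choose a positive measure set $E'\subset E$ on which each $\beta_{j,d}=\beta_j$ is constant and $\kappa_d$ stays in a very small open set.

Choose $3r$ blocks of $\ell+1$ typical elements of $E'$. Their lifts $\alpha_d$ commute. By (H3), any choice of one difference from each block gives generators of a subgroup of limited index in $L$.

Write unimodular functions modulo $\sim$ additively, and let $t_d$ denote composition with $\alpha_d$. Then (5.1) reads $\sum_{j\in J}t_d^{\,j}(v\circ\beta_j)=0$, with $\beta_0=\mathrm{id}$. For a block $d_0,\dots,d_\ell$, multiply these equations by the adjugate of the Vandermonde matrix $(t_{d_i}^{\,j})_{0\le i,j\le\ell}$. This gives
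$$\prod_{i<i'}\big(t_{d_i}t_{d_{i'}}^{-1}-1\big)\,v=0. \tag{6.1}$$
The identity remains true if each $t_{d_i}t_{d_{i'}}^{-1}$ is replaced by a positive power of itself.

Go through the maps $\gamma=\alpha_{d_i}\alpha_{d_{i'}}^{-1}$ of the first block in order. Suppose that the current set $Y=\{\psi\neq0\}\subset A\times E$ has measure at least $\eta|A|$. If $|\bigcup_{0\le N\le4/\eta}\gamma^{-N}A|\le2|A|$, then Cauchy–Schwarz gives $1\le N\le4/\eta$ with
$$|Y\cap\gamma^{-N}Y|\ge\eta^2|A|/4 .$$
The function $\Delta_{\gamma^N}v$ satisfies (5.1). By Lemmas 3.1(c) and 4.1 and ergodicity, there are two cases.

- If $\Delta_{\gamma^N}v\sim1$, record $\gamma^N$ and go to the next block.
- Otherwise $\mathbb E(\Delta_{\gamma^N}v|\mathcal B)=0$. Apply $\Delta_{\gamma^N}$ to $v$, to each $F_j$ and to $\psi_d$, and continue within the block.

By (6.1), each block ends with a recorded map. All these maps commute, so recorded symmetries survive later steps.

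There are at most $3r\binom{\ell+1}2$ steps. So all the numbers $1/\eta$ and $N$ are bounded in advance, independently of $E'$. Choosing the open set small enough therefore ensures the conditions on the unions, on $\iota(g_i)$ and on $\kappa(g_i)$. ∎

### 6.3. The set of symmetries is internal

For $h\in G$, let $\mathcal O_h$ be the cover of pairs $(u,u')$ of points of $\mathcal O$ lying over $\mathbf x$ and $T^h\mathbf x$. For $K\subset\mathcal O$, let $K_h$ be the set of pairs with both points in $K$. All lifts act diagonally.

The function $\bar v(u)v(u')$ satisfies (5.1) on $\mathcal O_h$. By Lemmas 3.1(c) and 4.1,
$$\big|\mathbb E\big(\bar v(u)v(u')\,\big|\,\mathcal B\big)\big|=1_{C_h}$$
for an admissible invariant set $C_h$. On $C_h$, the ratio $v(u')/v(u)$ is $\mathcal B$-measurable. For $h\in B$ put
$$C_h^*=\{(u,u')\in C_h:\zeta(u')=\kappa(h)\zeta(u)\},\qquad H=\{h\in B:|C_h^*|>0\}.$$

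The set $C_h^*$ is also invariant. If $h\in H$, ergodicity shows that almost every point has between $1$ and $n$ partners in $C_h^*$, on either side. Composing these relations gives
$$h,h'\in H,\quad h\pm h'\in B\quad\Longrightarrow\quad h\pm h'\in H. \tag{6.2}$$
Also $0,g_1,\dots,g_{3r}\in H$.

We want to use (6.2) an unlimited number of times, so we must prove that $H$ is internal. We do this by detecting $C_h$ with a single Gowers norm. This is the step that uses (H2).

Let $P$ be a bounded $\Sigma$-invariant function with tame support on a fibre product of translates of $\mathcal O$. Define
$$[P]_{e,e'}(x)=\sum_{w\text{ over }\mathbf x}P(\alpha_{\ell,e}w)\,\overline{P(\alpha_{\ell,e'}w)} .$$
By Lemma 3.1(b), this is a bounded function on $G$. The bracket turns tensor products into products, and
$$\mathbb E_{e,e'}\int[P]_{e,e'}=\big\|\mathbb E_e\,P\circ\alpha_{\ell,e}\big\|_2^2. \tag{6.3}$$
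Put
$$\tau_k(h)=\mathbb E_{e,e'}\big\|\Delta_h[F_0]_{e,e'}\big\|_{U^k},\qquad \mathfrak m(h)=\mathbb E_d\int_{C_h}|\psi_d(u)\psi_d(u')|^2 .$$
Taking an internal lifting of $[F_0]$ shows that $\tau_k$ is the standard part of an internal function of $h$.

**Lemma 6.2.** Uniformly in $h\in G$:

(a) $\tau_k(h)\ll|C_h\cap A_h|^{2^{-k}}$.

(b) For each $c>0$ there are $k$ and $c'>0$ such that $\mathfrak m(h)\ge c$ implies $\tau_k(h)\ge c'$.

*Proof.* Let $R_j(u,u')=\bar F_j(u)F_j(u')$ on $\mathcal O_h$. Then $[R_j]=\Delta_h[F_j]$ and $\mathbb E(R_j|\mathcal B)=1_{C_h}R_j$. By Lemma 3.1(c) and (d), for almost all $e,e'$,
$$W_j:=[1_{C_h}R_j]=\mathbb E\big(\Delta_h[F_j]\,\big|\,\mathcal N\big).$$
So $\tau_k(h)=\mathbb E_{e,e'}\|W_0\|_{U^k}$. The $W_j$ are bounded uniformly in $h$, and $\|W_0\|_1\le|C_h\cap A_h|$. This gives (a).

For (b), put $\Psi_d=[\psi_d]$, which is $\mathcal N$-measurable. Consider tuples $(w,(w_j)_{j\in J})$ of points of $\mathcal O_h$, with $w=(u,u')$ over $\mathbf x$ and $w_j$ over $T^{jd}\mathbf x$. On this fibre product define
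$$P=\psi_d(u)\overline{\psi_d(u')}\prod_j(1_{C_h}R_j)(w_j).$$
Then
$$[P]=\Psi_d\,\overline{T^h\Psi_d}\,\prod_jT^{jd}W_j .$$
The subset where $w\in C_h$ and $w_j=\alpha_{j,d}w$ for all $j$ is an invariant copy of $C_h$. On it, $P$ equals $P_d=1_{C_h}|\psi_d(u)\psi_d(u')|^2$. So (6.3) gives
$$\mathbb E_{d,e,e'}\int\Psi_d\,\overline{T^h\Psi_d}\,\prod_jT^{jd}W_j\ \ge\ \mathbb E_d\big\|\mathbb E_e\,P_d\circ\alpha_{\ell,e}\big\|_2^2. \tag{6.4}$$

Choose a tame $K$ with $\mathbb E_e|\alpha_{\ell,e}^{-1}A\setminus K|\le c/(4n)$. We have $0\le P_d\le1_{A_h}$. So if $\mathfrak m(h)\ge c$, then $\mathbb E_{d,e}\int_{K_h}P_d\circ\alpha_{\ell,e}\ge c/2$. Since $|K_h|$ is bounded, (6.4) is at least some $c_1>0$ independent of $h$.

It follows that there are $k_0$ and $c_2>0$, independent of $h$, with
$$\mathbb E_{d,e,e'}\Big\|\prod_jT^{jd}W_j\Big\|_{U^{k_0}}\ge c_2 .$$
Otherwise, countable saturation would give one $h$ and one bounded measurable family $U_{d,e,e'}$ whose Gowers norms all vanish almost surely, but which correlates with $\Psi_d\overline{T^h\Psi_d}$. This is impossible, because that function is $\mathcal N$-measurable.

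Finally, the $W_j$ are $\mathcal N$-measurable. By (H2) and the generalized von Neumann inequality, with $\mathbf h$ uniform in $G^{k_0}$,
$$\mathbb E_{d\in D}\Big\|\prod_jT^{jd}W_j\Big\|_{U^{k_0}}^{2^{k_0}}=\mathbb E_{\mathbf h}\,\Lambda\big((\Delta_{\mathbf h}W_j)_j\big)\le\mathbb E_{\mathbf h}\|\Delta_{\mathbf h}W_0\|_{U^q}\le\|W_0\|_{U^{k_0+q}}^{2^{k_0}}.$$
Since $\mu(E)>0$, this proves (b) with $k=k_0+q$. ∎

**Lemma 6.3.** The set $H$ is internal.

*Proof.* Let $c_0=\mathbb E_d\|\psi_d\|_2^2>0$. Apply Lemma 6.2(b) with $c=c_0^2/(2n|A|)$, obtaining $k$ and $c'$.

The set $\zeta(A)$ has at most one point over each point of $Z$. So continuity of $\kappa$ gives $|(C_h\cap A_h)\setminus C_h^*|\to0$ as $z(h)\to0$. By Lemma 6.2(a), there is a Bohr set $B'\subset B$, with frequencies in $\Xi$, on which $\tau_k(h)\ge c'/2$ implies $h\in H$. We can therefore choose a symmetric internal set $H^+$ with
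$$\{0\}\cup\{h\in B':\mathfrak m(h)\ge c\}\ \subset\ H^+\ \subset\ H .$$

We claim that every infinite sequence $(h_i)$ in $H$ has two terms whose difference lies in $H^+$. Define
$$\phi_i(u,d)=\sum_{u':\,(u,u')\in C^*_{h_i}}|\psi_d(u')|^2 .$$
Then $0\le\phi_i\le n$ and $\int\phi_i\ge c_0$. Also $\phi_i$ is supported where $\kappa(h_i)\zeta(u)\in\zeta(A)$.

Pass to a subsequence along which $z(h_i)$ converges and $\phi_i$ converges weakly in $L^2$. The sets $\kappa(h_i)^{-1}\zeta(A)$ then converge in measure. So the weak limit has integral at least $c_0$ on a set of measure $|A|$, and its squared norm is at least $c_0^2/|A|$.

Hence there are large $i<i'$ with $h_{i'}-h_i\in B'$ and $\langle\phi_i,\phi_{i'}\rangle\ge nc$. Composing the two relations gives $\langle\phi_i,\phi_{i'}\rangle\le n\,\mathfrak m(h_{i'}-h_i)$. This proves the claim.

By the claim, $H\subset S+H^+$ for some finite $S\subset H$. By (6.2), $H=B\cap(S+H^+)$, which is internal. ∎

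### 6.4. The contradiction

Let $t=\sum_in_i\iota(g_i)$, with internal integers $n_i$, and suppose $|t|_\infty\le\rho/2$. As $s$ runs from $0$ to $1$, the points $\sum_i\lfloor sn_i\rfloor\iota(g_i)$ stay within $\rho/2$ of the segment $[0,t]$. Changing one coefficient at a time gives a walk from $0$ to $t$ inside $\iota(B)$, with steps $\pm\iota(g_i)$. By (6.2), Lemma 6.3 and internal induction, $t\in\iota(H)$.

Let $I$ be the limited index from Lemma 6.1. We have shown that
$$H\supset\{Ih:|\iota(h)|_\infty\le\rho/(2I)\}.$$
By (H1), $\iota(I^{-1}\ell d)$ is uniformly distributed on the torus for $d\in D$. So $\ell d\in H$ with positive probability.

But $\mathbb E(v|\mathcal B)=0$, so Lemma 3.1(c) shows that $C_{\ell d}$ is null for almost every $d\in D$. This contradiction proves Theorem 2.2, and hence Theorem C. ∎

## 7. Proofs of Theorems A and B

**Corollary 7.1.** For all $\ell$ and $\varepsilon>0$ there are $C,\delta>0$, and for each $M\ge2$ a family $\mathcal T_M$ of at most $M^C$ functions on $[M]$ bounded by $1$, with the following property. Suppose that $w:[M]\to[-1,\infty)$ satisfies $|\mathbb E_{d\le M}w(d)\phi(d)|\le\delta$ for all $\phi\in\mathcal T_M$. Then, for every system and all $1$-bounded $f_j$,
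$$\Big\|\mathbb E_{d\le M}\,w(d)\prod_{j=1}^\ell T^{jd}f_j\Big\|_{L^1}\le\varepsilon .$$

*Proof.* Choose a prime $p$ with $(\ell+1)M<p<2(\ell+1)M$, and extend $w$ by zero to $\mathbb Z/p$. Use the constant $1$ and the restrictions of the tests in Theorem C, for a suitably smaller $\varepsilon$. Apply that theorem to the probability measure proportional to $1+w$. For all $1$-bounded sequences $u_j$, it gives
$$\Big|\mathbb E_{x,d\le M}\,w(d)\prod_{j=0}^\ell u_j(x+jd)\Big|\le\varepsilon .$$
Take $u_j(x)=f_j(T^x\omega)$, integrate in $\omega$, and take the supremum over $|f_0|\le1$. ∎

The conclusion also holds with $T^{j(b+d)}$ in place of $T^{jd}$, since this only changes the $f_j$.

We also use the following theorem [HK, Le]: the averages of $\prod_jT^{jd}f_j$ over intervals whose lengths tend to infinity converge in $L^2$, to a limit independent of the intervals. For uniformly bounded functions, $L^1$ and $L^2$ convergence are equivalent.

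### Proof of Theorem A

Let $S$ be the random set.

For part 1, take $M=N$ and $w=1_S/\sigma-1$. By Bernstein's inequality, each test fails with probability at most $4\exp(-c\delta^2\sigma N)$. If $\sigma N/\log N$ is large enough, all the tests pass with probability $1-o(1)$.

Apply Corollary 7.1 to the rotation on $\mathbb Z/kN$, with $\ell=k-1$ and $f_j=1_A$. By Szemerédi's theorem in Varnavides's form [Va], $A$ contains $\gg_{k,\alpha}N^2$ progressions. For small $\varepsilon$, it therefore contains $\gg_{k,\alpha}\sigma N^2$ progressions with difference in $S$.

For part 2, let $M$ be a power of $2$, let $M'\le M$, and put
$$w(d)=1_{d\le M'}\,\big(1_S(M+d)-\sigma_{M+d}\big)/\sigma_M .$$
Each test fails with probability at most $4\exp(-c\delta^2M\sigma_M)$, which decays faster than any power of $M$. By Borel–Cantelli, almost surely all the tests pass for all large $M$ and all $M'$.

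Since $M\sigma_M\le2\sum_{M/2<n\le M}\sigma_n$, summing over dyadic blocks gives, uniformly over systems,
$$\Big\|\sum_{n\le N}(1_S(n)-\sigma_n)\prod_jT^{jn}f_j\Big\|_{L^1}=o\Big(\sum_{n\le N}\sigma_n\Big).$$
Taking $f_j=1$ shows that $|S\cap[N]|\sim\sum_{n\le N}\sigma_n$. By partial summation, the $\sigma_n$-weighted averages have the same limit as the ordinary ones. ∎

### Proof of Theorem B

Almost surely $\sum\omega_jz^j$ converges for $|z|<1$. The germ of $a$ is then definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$, whose definable germs form a Hardy field [DMM].

Write $\Phi(t)=t^{(\log t)^c}$ and fix $c<c'<1$. For large $N$, put
$$m=\lfloor(\log N)^{c'}\rfloor,\qquad N'=m\Big\lfloor\frac N{m\log N}\Big\rfloor,\qquad R=\frac{\Phi(N)}{\sqrt N}.$$
Split $I=(N,N+N']$ into $m$ equal intervals $I_i$.

Fix a Schwartz function $K$ with $\hat K=1$ on $[-1,1]$, and put $K_R(t)=R^{-1}K(t/R)$. For a $1$-bounded measurable $\phi$ on $\mathbb R$, put
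$$\phi^\flat=\phi-\phi*K_R,\qquad S_i=\mathbb E_{n\in I_i}\phi^\flat(a(n)).$$
We claim that for any set $\mathcal I$ of pairwise nonadjacent indices,
$$\mathbb E\prod_{i\in\mathcal I}|S_i|^2\le N^{-|\mathcal I|/5}. \tag{7.1}$$

Expand the product over $n_i,n_i'\in I_i$. The tuples with $|n_i-n_i'|<N^{3/4}$ for every $i$ have proportion at most $N^{-(1/4-o(1))|\mathcal I|}$.

For any other tuple, choose $i$ with $|n_i-n_i'|\ge N^{3/4}$. Let $P(z)=z\prod(z-1/\log n)$, where the product is over all members of the tuple except $n_i$. Its coefficient vector has norm at most $4^m=N^{o(1)}$, and
$$|P(1/\log n_i)|\ge N^{-1/4}(\log N)^{-O(m)}=N^{-1/4-o(1)}.$$

Condition on the component of $(\omega_j)$ orthogonal to this coefficient vector. This fixes $a$ at all the other members of the tuple. It leaves $a(n_i)$ Gaussian, with standard deviation at least $RN^{1/5}$. Such a Gaussian density $g$ satisfies $\|g-g*K_R(-\cdot)\|_1\ll\exp(-N^{1/5})$, as one sees by taking Fourier transforms. So the tuple contributes at most $O(1)^m\exp(-N^{1/5})$. This proves (7.1).

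If $|\mathbb E_iS_i|>\delta/2$, then $|S_i|\ge\delta/4$ for at least $c_\delta m$ pairwise nonadjacent indices. By (7.1), this has probability at most
$$2^m(4/\delta)^{2m}N^{-c_\delta m/5}.$$

Apply this bound to all the functions $t\mapsto\phi(\lfloor t\rfloor-b)$, where $b,M\le2\Phi(N)$ are positive integers and $\phi\in\mathcal T_M$ is extended by zero. There are $\Phi(N)^{O(1)}=N^{o(m)}$ of them. By Borel–Cantelli, almost surely, for all large $N$, every one of them satisfies
$$|\mathbb E_{n\in I}\,\phi^\flat(a(n))|\le\delta/2 .$$

Now take $b=\lfloor a(N)\rfloor$ and $M=\lfloor a(N+N')\rfloor-b$. On $I$ we have $a'(t)=(1+o(1))\Phi'(N)=o(R)$, while $R=o(M)$. Since $\phi*K_R$ is $O(1/R)$-Lipschitz, comparison with an integral gives
$$\mathbb E_{n\in I}(\phi*K_R)(a(n))=\frac1M\int_{a(N)}^{a(N+N')}\phi+o(1).$$

So the function
$$w(d)=\frac M{N'}\,\#\{n\in I:\lfloor a(n)\rfloor=b+d\}-1$$
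passes all the tests of Corollary 7.1. The average of $\prod_jT^{j\lfloor a(n)\rfloor}f_j$ over $n\in I$ is therefore within $\varepsilon$, in $L^1$, of the average of $\prod_jT^{jd}f_j$ over $b<d\le b+M$. The latter converges to the ordinary limit.

Finally, cover an initial segment of $\mathbb N$ by consecutive blocks $I$; the last, incomplete block is negligible. Intersecting the almost sure events over all $\ell$ and all rational $\varepsilon>0$ completes the proof. ∎

## References

- [Al] D. Altman, *On Szemerédi's theorem with differences from a random set*, Acta Arith. 195 (2020); arXiv:1905.05045.
- [BC] J. Briët, D. Castro-Silva, *On the threshold for Szemerédi's theorem with random differences*, Electron. J. Combin. 31 (2024).
- [BDG] J. Briët, Z. Dvir, S. Gopi, *Outlaw distributions and locally decodable codes*, Theory Comput. 15 (2019).
- [BGo] J. Briët, S. Gopi, *Gaussian width bounds with applications to arithmetic progressions in random settings*, IMRN (2020).
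- [BGr] J. Briët, B. Green, *Multiple correlation sequences not approximable by nilsequences*, Ergodic Theory Dynam. Systems 42 (2022).
- [BMR] V. Bergelson, J. Moreira, F. Richter, *Multiple ergodic averages along functions from a Hardy field: convergence, recurrence and combinatorial applications*, Adv. Math. (2024).
- [BP] J. Brüdern, A. Perelli, *Goldbach numbers in sparse sequences*, Ann. Inst. Fourier 48 (1998).
- [Da] G. Dahia, *Szemerédi's theorem with random differences and arithmetic Kakeya*, arXiv:2610.18859.
- [DMM] L. van den Dries, A. Macintyre, D. Marker, *The elementary theory of restricted analytic fields with exponentiation*, Ann. of Math. 140 (1994).
- [FK] A. Ferré Moragues, A. Koutsogiannis, *Furstenberg systems of certain sequences of superpolynomial growth*, arXiv preprint (2025).
- [FLW] N. Frantzikinakis, E. Lesigne, M. Wierdl, *Random differences in Szemerédi's theorem and related results*, J. Anal. Math. 130 (2016).
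- [Fr10] N. Frantzikinakis, *Multiple recurrence and convergence for Hardy sequences of polynomial growth*, J. Anal. Math. 112 (2010).
- [Fr16] N. Frantzikinakis, *Some open problems on multiple ergodic averages*, arXiv:1103.3808.
- [Fr21] N. Frantzikinakis, *Joint ergodicity of sequences*, arXiv:2102.09967.
- [Fu] H. Furstenberg, *Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions*, J. Anal. Math. 31 (1977).
- [FW] N. Frantzikinakis, M. Wierdl, *A Hardy field extension of Szemerédi's theorem*, Adv. Math. 222 (2009).
- [GTZ] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).
- [HK] B. Host, B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).
- [Le] A. Leibman, *Convergence of multiple ergodic averages along polynomials of several variables*, Israel J. Math. 146 (2005).
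- [OA] OpenAI, *Rokhlin's multiple-mixing problem for one transformation*, preprint (2026).
- [Pa] K. R. Parthasarathy, *Probability Measures on Metric Spaces*, Academic Press, 1967.
- [Va] P. Varnavides, *On certain sets of positive density*, J. London Math. Soc. 34 (1959).
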